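\documentclass[11pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{hyperref}

\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{theorem}[subsection]{Theorem}
\newtheorem{proposition}[subsection]{Proposition}
\newtheorem{lemma}[subsection]{Lemma}
\newtheorem{corollary}[subsection]{Corollary}

\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\N}{\mathrm{N}}

\title{The circle problem in totally real fields and Hilbert modular groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We sum the number of representations as a sum of two squares over the integers of a totally real field lying in a box of volume $V$, and we obtain the error term $O(V^{14/45+\epsilon})$ for every degree and every shape of the box. The proof rests on a twelfth moment bound on the quotient by the Hilbert modular group.
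\end{abstract}

\maketitle

\section{Introduction}

Let $r(n)$ be the number of ways of writing $n$ as a sum of two squares. In the Gauss circle problem one looks for the exponents $\alpha$ such that
\begin{equation}\label{circle}
 \sum_{n\le x} r(n)=\pi x+O(x^\alpha),
\end{equation}
and it is expected that any $\alpha>1/4$ will do. Poisson summation and a trivial estimate give Sierpi\'nski's value $1/3$. Adapting the method of Bombieri and Iwaniec \cite{BI}, Iwaniec and Mozzochi \cite{IM} reached $\alpha>7/22$. This was lowered to $131/416$ by Huxley \cite{Hu} and to $0.31448\dots$ by Li and Yang \cite{LY}, who point to $5/16$ as the apparent limit of these techniques. See also the recent preprint \cite{CGZZ}.

\medskip

Now let $K$ be a totally real field of degree $d$, with ring of integers $\OO$ and discriminant $\Delta$. For $\lambda\in\OO$ with conjugates $\lambda_1,\dots,\lambda_d$, let $r(\lambda)$ count the pairs $(\xi,\eta)\in\OO^2$ with $\lambda=\xi^2+\eta^2$. Since the work of Siegel \cite{Si}, arithmetic functions on $\OO$ are averaged by bounding each conjugate separately, and \eqref{circle} becomes
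\begin{equation}\label{schaal}
 \sum_{\substack{0\le\lambda_i<V_i\\ 1\le i\le d}} r(\lambda)=\frac{\pi^d}{\Delta}V+O(V^\alpha),
 \qquad V=V_1\cdots V_d\ge1 .
\end{equation}
Schaal proved this for $\alpha>2/3$ in real quadratic fields \cite{Sc1} and for $\alpha>d/(d+1)$ in general \cite{Sc2}. His theorem is the point of departure of the paper of Chamizo and Miatello \cite{CM} on the correlation $r(\lambda)r(\lambda+1)$. Smoothing all the sides of the box at a common relative scale leads to the exponent $d/(d+2)$; see Rausch \cite{Ra} for later work on the problem. These exponents tend to $1$ with the degree, and we know of no earlier result that avoids this.

Our aim is to remove the dependence on the degree, and to do so with an exponent below both $1/3$ and $5/16$.

\begin{theorem}\label{th1}
For every totally real field, \eqref{schaal} holds for any
\[
 \alpha>\frac{14}{45}=0.3111\dots
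\]
The implied constant depends only on $K$ and $\alpha$, and $V_1,\dots,V_d$ are arbitrary positive numbers with $V\ge1$.
\end{theorem}

This is a special case of a result on lattice points in products of discs. The ring $\OO$ acts on $\E=(\R^2)^d$, with $\lambda$ multiplying the $i$-th plane by $\lambda_i$. An \emph{$\OO$-lattice} is a lattice in $\E$ that is stable under this action.

\begin{theorem}\label{th2}
Let $\Lambda$ be an $\OO$-lattice of covolume $|\Lambda|$. Let $D_1,\dots,D_d\subset\R^2$ be open or closed discs with arbitrary centres and with radii $R_1,\dots,R_d$, and put $R=R_1\cdots R_d$. Then for every $\epsilon>0$
\[
 \#\big(\Lambda\cap (D_1\times\dots\times D_d)\big)=\frac{\pi^dR^2}{|\Lambda|}+O_{\Lambda,\epsilon}\big(1+R^{28/45+\epsilon}\big).
\]
\end{theorem}

The integers of a CM field form a lattice of this kind. In the next statement, comparison with the boundary would only give $O(B^{n-1})$.

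\begin{corollary}\label{cm}
In a CM field of degree $n$ and discriminant $\Delta'$, the number of algebraic integers with all their conjugates of modulus at most $B\ge1$ is
\[
 (2\pi)^{n/2}|\Delta'|^{-1/2}B^{n}+O\big(B^{14n/45+\epsilon}\big).
\]
\end{corollary}

{\sc Remark}.
For $d=2$ and $V_2<1<V_1$, the asymptotic formula of \cite{CM} for the sum of $r(\lambda)r(\lambda+1)$ requires $V_1V_2^2\to\infty$, and the computations there suggest that it may persist further. We do not settle that question. Four applications of Theorem~\ref{th1} do give its first moment analogue,
\[
 \sum_{\substack{0\le\lambda_1<V_1\\ 0\le\lambda_2<V_2}}r(\lambda+1)\sim\frac{\pi^2}{\Delta}V_1V_2
 \qquad\text{as } V_1\to\infty \text{ with } V_1^{-31/45+\epsilon}\le V_2<1,
\]
which passes the threshold $V_2=V_1^{-1/2}$ because $14/45<1/2$.

\medskip

The proof has three ingredients. The main one is a bound for the twelfth moment of the relevant exponential sums when the lattice runs over $\mathrm{SL}_2(\R)^d/\mathrm{SL}_2(\OO)$ and the centre runs over a torus. Small affine deformations of an arc of a circle change the phase by cubic polynomials. As the measure is invariant, the decoupling theorem for the twisted cubic \cite{BDG} can be applied at each scale and at each real place in turn. Decoupling entered this subject with Bourgain \cite{Bo}, and the iteration by short steps is in the spirit of Pramanik and Seeger \cite{PS}.

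The second ingredient deals with the shorter sums. It adapts to $\OO$-lattices the derivative test that Heath-Brown \cite{HB} derived from Vinogradov's mean value theorem.

The third is to decompose each disc dyadically towards its boundary, and to separate the resulting terms according to the \emph{product} of the scales. This is the hyperbolic cross of approximation theory, and it is what eliminates the degree. Related decompositions appear in Skriganov's work \cite{Sk} on algebraic lattices in boxes. The count of vertices of Penrose tilings in \cite{HL} is a relative of the case $d=2$, with a fixed polygonal window in the second plane.

\section{Notation and basic concepts}

We write $e(t)=e^{2\pi it}$ and regard $K$ as a subset of $\R^d$. The absolute norm is $\N$ and the different is $\mathfrak d$, so that the lattice dual to a fractional ideal $\mathfrak a$ is $\mathfrak a^{-1}\mathfrak d^{-1}$. Implied constants may depend on $K$, on $\epsilon$ and on any lattice that has been fixed, but the constants in exponents such as $T^{O(\epsilon)}$ or $\ell^{O(1)}$ depend only on $d$.

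One convention is used throughout: \emph{when a letter carries a subscript $i=1,\dots,d$ and denotes a positive parameter, the same letter without subscript denotes the product.} Thus $H=H_1\cdots H_d$, and likewise for $R$, $T$, $L$, $\delta$, $\sigma$ and $\rho$.

The group $G=\mathrm{SL}_2(\R)^d$ acts linearly on $\E$. The Hilbert modular group $\Gamma=\mathrm{SL}_2(\OO)$ is a lattice in $G$ and it preserves $\OO^2\subset\E$. We denote by $dg$ the invariant probability measure on $G/\Gamma$, and by $dx$ that on the torus $\T=\E/(\mathfrak d^{-1})^2$ dual to $\OO^2$. For $v,w\in\OO^2$ we write $v\wedge w\in\OO$ for their determinant. The \emph{content} $\mathfrak c(v)$ is the ideal generated by the two coordinates of $v$. It is invariant under $\Gamma$, and $v\wedge w\in\mathfrak c(v)\mathfrak c(w)$.

\medskip

Let $H_i,R_i>0$ be such that $T_i=R_iH_i\ge1$. A \emph{wave} is a function on $\E$ of the form
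\begin{equation}\label{wave}
 F(\xi)=\prod_{i=1}^d a_i(\xi_i/H_i)\,e\big(\pm R_i|\xi_i|\big),
\end{equation}
with independent signs, where each $a_i$ is smooth, is supported in $1/2\le|z|\le2$, and has its derivatives of each order bounded by a constant depending only on the order. The wave is \emph{radial} if all the $a_i$ are. The sums to be estimated are
\[
 S(F;g,x)=\sum_{v\in\OO^2}F(gv)\,e(x\cdot v),\qquad g\in G,\quad x\in\T .
\]
They can be large when $g$ is high in a cusp, because of vectors of large content. So, for a finite set $\M$ of nonzero ideals, we let $S_\M$ be the sum restricted to $\mathfrak c(v)\in\M$ and we put
\[
 \|F\|_\M=\Big(\int_{G/\Gamma}\int_\T|S_\M(F;g,x)|^{12}\,dx\,dg\Big)^{1/12}.
\]
The inner integral is right $\Gamma$-invariant, so this is well defined. The invariance of $dx$ and $dg$ shows that
\begin{equation}\label{inv}
 \|F\|_\M\ \text{ is unchanged if $F(\xi)$ is replaced by }F(g'\xi)\,e(y\cdot\xi),\qquad g'\in G,\ y\in\E .
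\end{equation}

We shall quote two deep results. The first is due to Bourgain, Demeter and Guth \cite{BDG}. For this formulation see \cite[Theorem 1.2 and \S3.3]{GLYZ}.

\begin{theorem}\label{dec}
Let $\ell$ be a power of $2$. For each integer $|j|\le\ell$ let $f_j\in L^{12}(\R^3)$ have Fourier transform supported within distance $C\ell^{-3}$ of the arc $\{(t,t^2,t^3):|t-j/\ell|\le2/\ell\}$. Then
\[
 \Big\|\sum_jf_j\Big\|_{12}\ll_{C,\epsilon}\ell^{\epsilon}\Big(\sum_j\|f_j\|_{12}^2\Big)^{1/2}.
\]
\end{theorem}

The second is the case of degree five of Vinogradov's mean value theorem in number fields, due to Wooley \cite[\S15]{Wo}.

\begin{theorem}\label{vmv}
If $L\ge1$ and $\mathcal B\subset\{\lambda\in\OO:|\lambda_i|\le L_i\}$, then
\[
 \int_{(\R^d/\mathfrak d^{-1})^5}\Big|\sum_{\lambda\in\mathcal B}e\Big(\sum_{j=1}^5\alpha_j\cdot\lambda^j\Big)\Big|^{30}d\alpha\ll L^{15+\epsilon}.
\]
\end{theorem}

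The integral counts, up to a constant, the solutions of a homogeneous system. Hence, after multiplying by a unit, this statement follows from the usual one in which all the $L_i$ are equal.

\section{Two arithmetic lemmas}

The shape of the box plays no role in our results because the following bounds involve only volumes. Boxes have their sides parallel to the axes.

\begin{lemma}\label{box}
Let $L_1,\dots,L_d>0$.
\begin{enumerate}
\item[(a)] A box in $\R^d$ with sides $L_i$ contains $O(1+L/\N\mathfrak a)$ elements of a fractional ideal $\mathfrak a$. The box $|\lambda_i|\le L_i$ contains $\gg L$ elements of $\OO$.
\item[(b)] If $\mathfrak a$ is an integral ideal, the sum of $1/\N\lambda$ over the nonzero $\lambda\in\mathfrak a$ with $|\lambda_i|\le L_i$ is $O\big(\log^d(2+L)/\N\mathfrak a\big)$.
\item[(c)] Let $g$ lie in a fixed compact subset of $G$, and consider the nonzero $v\in\OO^2$ with $|(gv)_i|\le L_i$. They satisfy $\N\mathfrak c(v)\ll L$, their number is $O(L^2)$, and the sum of $\prod_i|(gv)_i|^{-1}$ over them is $O\big(L\log^d(2+L)\big)$.
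\end{enumerate}
\end{lemma}

\begin{proof}
The difference of two distinct elements of $\mathfrak a$ has norm at least $\N\mathfrak a$. So a box of volume less than $\N\mathfrak a$ contains at most one of them, and the upper bound in (a) follows on cutting the box into slabs. By averaging, some box with sides $L_i$ contains at least $L/\sqrt\Delta$ elements of $\OO$, and subtracting one of them gives the lower bound.

In (b) we have $L_i/L\le|\lambda_i|\le L_i$, so there are $O(\log^d(2+L))$ dyadic ranges $U_i<|\lambda_i|\le2U_i$ to consider. Each is empty unless $U\gg\N\mathfrak a$, and then by (a) it contributes $O(1/\N\mathfrak a)$.

In (c) both coordinates of $v$ lie in a box with sides $O(L_i)$, and one of them is nonzero. This gives $1\le\N\mathfrak c(v)\ll L$ and, by (a), the bound $O(L^2)$. The last assertion follows by the dyadic argument just used.
\end{proof}

A \emph{sector} of widths $\delta_1,\dots,\delta_d$ is a set
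\[
 \big\{\xi\in\E\;:\;H_i/4\le|\xi_i|\le4H_i,\ \ |\arg\xi_i-\theta_i|\le\delta_i\ \text{ for all }i\big\}.
\]
The point of the next lemma is that it is uniform in the cusps.

\begin{lemma}\label{sector}
For any $g\in G$, the number of $v\in\OO^2$ of content $\mathfrak m$ such that $gv$ lies in a given sector is $O\big(1+H^2\delta/(\N\mathfrak m)^2\big)$. Only $O(1)$ of them lie on a given line $Kw$.
\end{lemma}

\begin{proof}
Two such vectors on a line $Kw$ differ by a unit factor whose conjugates are at most $16$ in modulus. This proves the second assertion. In general $v\wedge v'$ belongs to $\mathfrak m^2$ and has norm $O(H^2\delta)$, because $g$ preserves determinants. It therefore vanishes if $H^2\delta/(\N\mathfrak m)^2$ is small enough, and we reduce to that case by subdividing the range of $\arg\xi_1$.
\end{proof}

\section{A twelfth moment bound}

In this section $1\le H\le R$, and all the ideals in the sets $\M$ have norm $O(H)$. By Lemma~\ref{sector}, for every $g\in G$ we have
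\begin{equation}\label{terms}
 \#\big\{v\;:\;\mathfrak c(v)\in\M,\ H_i/4\le|(gv)_i|\le4H_i\big\}\ll H^2\le T .
\end{equation}
When $H\le R^{1/3}$, the following result says that these $H^2$ terms show square root cancellation in $L^{12}$.

\begin{proposition}\label{moment}
Let $C$ be a large constant and let $\M$ be the set of nonzero ideals of norm at most $CH$. For any wave $F$,
\[
 \|F\|_\M\ll T^\epsilon\big(H+R^{-5/36}H^{17/12}\big).
\]
\end{proposition}

We fix a small $\epsilon$. By \eqref{terms} we may assume that $T$ is large, and we take a power of two $\ell\asymp T^\epsilon$. A \emph{piece} of widths $\delta_i\le\ell^{-3}$ is a function
\[
 F(\xi)=\prod_{i=1}^d b_i\Big(\ell^3\Big(\frac{|\xi_i|}{h_i}-1\Big),\frac{\arg\xi_i-\theta_i}{\delta_i}\Big)\,e\big(\pm R_i|\xi_i|\big),
\]
where $H_i/3\le h_i\le3H_i$ and the $b_i$ are smooth functions supported in $[-1,1]^2$ with bounded derivatives of each order. Fix a smooth $\psi$ supported in $[-1,1]$ with $\sum_j\psi(t-j)=1$. Multiplying $b_1(s,t)$ by $\psi(\ell t-j)$ gives a subdivision $F=\sum_{|j|\le\ell}F_j$ into pieces with $\delta_1$ replaced by $\delta_1/\ell$. The same can be done at any other place.

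\begin{lemma}\label{step}
If $T_1\delta_1^2\ge\ell^8$ then
\[
 \|F\|_\M\ll\ell^\epsilon\Big(\sum_j\|F_j\|_\M^2\Big)^{1/2}+T^{-10}.
\]
\end{lemma}

\begin{proof}
By \eqref{inv} we may assume $\theta_1=0$. Write $\xi_1=(h_1P,h_1\delta_1Q)$, so that
\[
 \pm R_1|\xi_1|=\pm R_1h_1P+\kappa\,\varphi(P,Q),
\]
where
\[
 \kappa=\pm R_1h_1\delta_1^2,\qquad
 \varphi(P,Q)=\frac{Q^2}{P+\sqrt{P^2+\delta_1^2Q^2}} .
\]
We have $|\kappa|\gg\ell^8$. For $P\asymp1$ and $Q\ll1$, the function $\varphi-Q^2/(2P)$ and its derivatives are $O(\delta_1^2)$.

For $y\in\R^3$ let $g_y\in G$ act trivially on $\xi_2,\dots,\xi_d$, and on the first plane by
\[
 (P,Q)\longmapsto(P_y,Q_y)=\Big(e^{-2y_2/(3\kappa)}P-\frac{2y_3}{\kappa}Q,\ e^{2y_2/(3\kappa)}Q\Big).
\]
Put $F_j^y(\xi)=F_j(g_y\xi)\,e(y_1Q\mp R_1h_1P_y)$, and define $F^y$ in the same way. The added phase is linear in $\xi$, so \eqref{inv} gives
\begin{equation}\label{same}
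 \|F_j^y\|_\M=\|F_j\|_\M\quad\text{and}\quad\|F^y\|_\M=\|F\|_\M\qquad\text{for all }y.
\end{equation}

Now fix $\xi$ such that $F_j^y(\xi)\ne0$ for some $|y|\le\ell^4$. For $y$ in this ball, $g_y$ moves $(P,Q)$ by $O(\ell^4/|\kappa|)=O(\ell^{-4})$. Hence $t=(\arg\xi_1)/\delta_1$ satisfies $|t-j/\ell|\le2/\ell$, and we have $P=1+O(\ell^{-3})$ and $Q=t+O(\ell^{-3})$. The part of the phase of $F_j^y(\xi)$ that depends on $y$ is $y_1Q+\kappa\varphi(P_y,Q_y)$. Its gradient at $y=0$ is
\begin{align*}
 \omega&=\Big(Q,\ \tfrac23(Q\varphi_Q-P\varphi_P),\ -2Q\varphi_P\Big)\\
 &=\Big(Q,\frac{Q^2}{P},\frac{Q^3}{P^2}\Big)+O(\delta_1^2)=(t,t^2,t^3)+O(\ell^{-3}).
\end{align*}
Its derivatives of order $k\ge2$ are $O(|\kappa|^{1-k})=O(\ell^{-4k})$. The derivatives of order $k$ of the amplitude are $O\big((\ell^3/|\kappa|)^k\big)$, which is also $O(\ell^{-4k})$. Thus, if $\eta\neq0$ is a fixed smooth function supported in the unit ball,
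\[
 \eta(y/\ell^4)F_j^y(\xi)=e(\omega\cdot y)\,W(y/\ell^4),
\]
where $W$ is supported in the unit ball and has bounded derivatives of each order. Removing from $W(y/\ell^4)$ its frequencies larger than $\ell^{-3}$ changes it by $O_A(\ell^{-A})$ in $L^{12}(\R^3)$, for any $A$.

For fixed $g$ and $x$ put $f_j(y)=\eta(y/\ell^4)S_\M(F_j^y;g,x)$. By \eqref{terms}, $f_j$ is within $O(T^{-20})$ in $L^{12}(\R^3)$ of a function that satisfies the hypothesis of Theorem~\ref{dec}. Therefore, uniformly in $g$ and $x$,
\[
 \Big\|\sum_jf_j\Big\|_{12}\ll\ell^\epsilon\Big(\sum_j\|f_j\|_{12}^2\Big)^{1/2}+T^{-10}.
\]
Take the $L^{12}$ norm in $(g,x)$ and use Minkowski's inequality on the right. By Fubini's theorem and \eqref{same}, the norm of $f_j$ in all the variables is $\|\eta(\cdot/\ell^4)\|_{12}\|F_j\|_\M$, and similarly for $\sum f_j$ and $F$. It remains to divide by $\|\eta(\cdot/\ell^4)\|_{12}\gg1$.
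\end{proof}

Given $T^{-1/2}\le\sigma\le1$, we write $\sigma=T^{-c}$ and $\sigma_i=T_i^{-c}$, so that $T_i^{-1/2}\le\sigma_i\le1$. A \emph{$\sigma$-piece} is a piece with $\ell^{-3}\sigma_i\le\delta_i\le\sigma_i$ for all $i$.

\begin{lemma}\label{iterate}
For any wave $F$ and $T^{-1/2}\le\sigma\le1$ there is a $\sigma$-piece $F'$ such that
\[
 \|F\|_\M\ll T^{O(\epsilon)}\sigma^{-1/2}\|F'\|_\M+1.
\]
\end{lemma}

\begin{proof}
A partition of unity splits $F$ into $O(\ell^{6d})$ pieces with all widths equal to $\ell^{-3}$, and we keep the one of largest norm. At each place in turn we subdivide as long as $\delta_i>\sigma_i$, always keeping the piece of largest norm.

When $T_i\delta_i^2\ge\ell^8$, a subdivision costs a factor $O(\ell^{1/2+\epsilon})$ by Lemma~\ref{step}. As $\sigma_i\ge T_i^{-1/2}$, this condition fails for at most four subdivisions at each place, and for these the triangle inequality costs $O(\ell)$. There are $O_\epsilon(1)$ steps in all, so the derivatives of the $b_i$ and the accumulated constants remain bounded. The total factor is $\ll\ell^{O(1)}\sigma^{-1/2-\epsilon}$, and the terms $T^{-10}$ add up to $O(1)$.
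\end{proof}

When $H>R^{1/3}$ this process has to stop before the pieces contain a single primitive vector, and we need some cancellation inside them.

\begin{lemma}\label{sup}
Let $Y=HR^{-1/3}\ge1$ and $\sigma=R^{-2/3}$. Let $C_1$ be a large constant and let $\M_0$ be the set of nonzero ideals of norm at most $C_1Y$. For any $\sigma$-piece $F'$, uniformly in $g\in G$ and $x\in\T$,
\[
 S_{\M_0}(F';g,x)\ll T^{O(\epsilon)}Y^{3/2}.
\]
\end{lemma}

\begin{proof}
Note that $H^2\sigma=Y^2$ and $T\sigma^2=Y\ge1$. Absorbing a rotation into $g$, we may assume $\theta_i=0$. Let $\tilde v$ be the vector $gv$ expressed in the coordinates $(P_i,Q_i)$ given by $\xi_i=(H_iP_i,H_i\sigma_iQ_i)$. In these coordinates $F'$ is supported in a box $P_i\asymp1$, $Q_i\ll1$, and the derivatives of order $k$ of its amplitude are $O(\ell^{3k})$.

The vectors $\tilde v$ form a lattice of covolume $\Delta Y^{-2}$. By Minkowski's theorem there is a nonzero $w\in\OO^2$ such that $s_i=|\tilde w_i|\ll Y^{-1/d}$ for all $i$. Put $\mathfrak c=\mathfrak c(w)$. If $F'(gv)\ne0$, then $n=v\wedge w\in\mathfrak c$ satisfies
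\begin{equation}\label{nbox}
 |n_i|\ll H_i^2\sigma_is_i ,
\end{equation}
so it lies in a box of volume $O(Y^2s)=O(Y)$.

The terms with $n=0$ contribute $O(\#\M_0)=O(Y)$ by Lemma~\ref{sector}. If $n\ne0$, then $\mathfrak c(v)$ divides $n$, and so it belongs to $\M_0$ automatically when $C_1$ is large. For each such $n$ we are therefore summing over a full coset $v=v_0+\lambda w$ with $\lambda\in\mathfrak c^{-1}$, and the summand has the form $\prod_i\Phi_i(\lambda_i)$.

The function $\Phi_i$ is supported in an interval of length $O(1/s_i)$, and the $k$-th derivative of its amplitude is $O\big((\ell^3s_i)^k\big)$. On this interval the second derivative of its phase is
\[
 \pm\frac{R_in_i^2}{|(gv_0)_i+\lambda_i(gw)_i|^{3}},
\]
of size $Z_is_i^2$, where $Z_i=R_in_i^2H_i^{-3}s_i^{-2}$. The third derivative is $O(Z_is_i^3)$, because $|(gw)_i|\le H_is_i$. We use the second derivative test near the stationary range and two integrations by parts outside it. For some real $m_i$ this gives
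\[
 \widehat\Phi_i(\mu)\ll\frac{\ell^{6}}{s_i(1+Z_i)^{1/2}}\Big(1+\frac{|\mu-m_i|}{s_i(1+Z_i)}\Big)^{-2}.
\]
By \eqref{nbox} we have $1+Z_i\ll T_i\sigma_i^2$, so $\prod(1+Z_i)\ll Y$. Also $s^{-1}Z^{-1/2}=Y^{3/2}/\N n$. Apply Poisson summation over $\mathfrak c^{-1}$, and Lemma~\ref{box}(a) to the dual ideal $\mathfrak c\mathfrak d^{-1}$ in boxes with sides $s_i(1+Z_i)$. The sum over the coset is
\[
 \ll\frac{\ell^{6d}\,\N\mathfrak c}{s\prod(1+Z_i)^{1/2}}\Big(1+\frac{s\prod(1+Z_i)}{\N\mathfrak c}\Big)
 \ll\ell^{6d}\Big(\frac{\N\mathfrak c}{\N n}\,Y^{3/2}+Y^{1/2}\Big).
\]
There are $O(Y)$ values of $n$, and Lemma~\ref{box}(b) completes the proof.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{moment}]
Let $Y=HR^{-1/3}$. Take $\M_0$ as in Lemma~\ref{sup} if $Y\ge1$, and empty otherwise. We may suppose $C\ge C_1\ge1$, so that $\M_0\subset\M$.

For $\mathfrak m\in\M\setminus\M_0$ choose $\sigma=\min\big(1,(\N\mathfrak m/H)^2\big)$. Since $\N\mathfrak m\ge\max(1,Y)$ and $H^2T^{-1/2}=Y^{3/2}$, we have $\sigma\ge T^{-1/2}$. By Lemma~\ref{sector} every $\sigma$-piece satisfies $\|F'\|_{\{\mathfrak m\}}\ll1$. Lemma~\ref{iterate} then gives $\|F\|_{\{\mathfrak m\}}\ll T^{O(\epsilon)}H/\N\mathfrak m$, and the sum over $\mathfrak m$ is $\ll T^{O(\epsilon)}H$.

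For $\M_0$ choose $\sigma=R^{-2/3}$. By Parseval's identity and Lemma~\ref{sector}, a $\sigma$-piece satisfies
\[
 \int_\T|S_{\M_0}(F';g,x)|^2dx\ll\sum_{\mathfrak m\in\M_0}\Big(1+\frac{Y^2}{(\N\mathfrak m)^2}\Big)\ll Y^2 .
\]
Together with Lemma~\ref{sup} this yields $\|F'\|_{\M_0}^{12}\ll T^{O(\epsilon)}Y^{17}$. Hence
\[
 \|F\|_{\M_0}\ll T^{O(\epsilon)}R^{1/3}Y^{17/12}=T^{O(\epsilon)}R^{-5/36}H^{17/12}.
\]
We add the two contributions and rename $\epsilon$.
\end{proof}

\section{Exponential sum estimates}

From now on $g\in G$ is fixed, and the bounds are uniform in $x\in\T$. We first pass from the mean value to a single lattice. For a radial wave the rotations cost nothing in this step.

\begin{proposition}\label{long}
If $F$ is a radial wave and $1\le H\le R$, then
\[
 S(F;g,x)\ll R^\epsilon\big(R^{1/6}H^{4/3}+R^{1/36}H^{7/4}\big).
\]
\end{proposition}

\begin{proof}
For $z=(z_i,z_i')\in[0,1]^{2d}$ let $b(z)\in G$ have components
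\[
 \begin{pmatrix}1&z_i'/T_i\\0&1\end{pmatrix}\begin{pmatrix}e^{z_i/T_i}&0\\0&e^{-z_i/T_i}\end{pmatrix}.
\]
For $y\in([0,1]^2)^d$ put $x(y)=x+(y_i/H_i)_i$, and for $k\in\mathrm{SO}_2(\R)^d$ put
\[
 \Psi_k(z,y)=S\big(F;kb(z)g,x(y)\big).
\]
As $F$ is radial, $\Psi_k(0,0)=S(F;g,x)$. The fundamental theorem of calculus in each variable, followed by H\"older's inequality, gives
\[
 |S(F;g,x)|^{12}\ll\sum_I\iint|\partial_I\Psi_k|^{12}\,dy\,dz,
\]
where $I$ runs over the subsets of the $4d$ variables.

A derivative in $z_i$ or $z_i'$ applies to $F$ a linear vector field in $\xi_i$ with coefficients $O(1/T_i)$. A derivative in $y_i$ multiplies $F$ by a linear form in $\xi_i$ with coefficients $O(1/H_i)$. Both operations preserve the form \eqref{wave}. Hence $\partial_I\Psi_k$ is a linear combination, with bounded coefficients, of sums $S(F^*;kb(z)g,x(y))$, where $F^*$ runs over $O(1)$ waves independent of $k$, $z$ and $y$. Since $kb(z)g$ stays in a fixed compact set, Lemma~\ref{box}(c) allows us to replace $S$ by $S_\M$, with $\M$ as in Proposition~\ref{moment}.

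Now integrate also over $k$. By Lemma~\ref{box}(a) and $H\ge1$, the image of $dy$ in $\T$ is $\ll H^2dx$. By the Iwasawa decomposition, the image of $dk\,dz$ in $G/\Gamma$ is $\ll T^2dg$. Therefore
\[
 S(F;g,x)\ll(H^2T^2)^{1/12}\max_{F^*}\|F^*\|_\M=R^{1/6}H^{1/3}\max_{F^*}\|F^*\|_\M ,
\]
and we apply Proposition~\ref{moment}.
\end{proof}

This bound is no better than the trivial one when $H\le R^{1/4}$. Near that value we sum along lines instead.

\begin{proposition}\label{short}
If $F$ is a wave and $H^3\le R\le H^5$, then
\[
 S(F;g,x)\ll R^\epsilon\big(R^{1/30}H^{11/6}+R^{1/15}H^{17/10}\big).
\]
\end{proposition}

\begin{proof}
We have $H\ge1$ and $H^4\le T\le H^6$. For $z=(p,q)$ put $f_j(z)=\partial_p^j|z|/j!$, which is homogeneous of degree $1-j$. Near the half-line $p=0$, $q>0$,
\[
 f_4=-\frac1{8q^3}+\frac{15p^2}{16q^5}+\cdots,\qquad f_5=\frac{3p}{8q^5}+\cdots
\]
So the Jacobian of $(f_4,f_5)$ and the Hessian of $f_4$ do not vanish on that half-line. Consequently, on any small disc close to it and with $|z|\asymp1$:
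\begin{enumerate}
\item[(i)] the map $(f_4,f_5)$ is bi-Lipschitz;
\item[(ii)] $|\nabla f_4|\asymp1$, and $\arg\nabla f_4(z)$ is a bi-Lipschitz function of $\arg z$.
\end{enumerate}

By a fixed partition of unity we may assume that each $a_i$ in \eqref{wave} is supported in a small disc. As $gK^2$ is dense in $\E$, we can fix $w\in\OO^2$ such that each $(gw)_i$ is almost perpendicular to the centre of the $i$-th disc. In the $i$-th plane take orthonormal coordinates $(p,q)$ with the $p$-axis along $(gw)_i$ and with $q>0$ on the disc. Then (i) and (ii) hold on the doubled discs. Let $\mathcal V$ be the set of $v\in\OO^2$ such that each $(gv)_i/H_i$ lies in the corresponding doubled disc. We have $\#\mathcal V\ll H^2$.

Put $L_i=H_iT_i^{-1/6}$, so that $L\ge1$. Let $\mathcal B=\{\lambda\in\OO:|\lambda_i|\le cL_i\}$, with $c>0$ a small constant. Then $\#\mathcal B\gg L$, and shifting $v$ by $\lambda w$ gives
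\[
 S(F;g,x)\ll\frac1L\sum_{v\in\mathcal V}\Big|\sum_{\lambda\in\mathcal B}F\big(g(v+\lambda w)\big)e(x\cdot\lambda w)\Big|.
\]
Expand the phase in $\lambda_i$ up to degree five. Since $T_i(L_i/H_i)^6=1$, the inner sum equals
\begin{equation}\label{weyl}
 \sum_{\lambda\in\mathcal B}W\Big(\frac{\lambda_1}{L_1},\dots,\frac{\lambda_d}{L_d}\Big)\,e\Big(\sum_{j=1}^5\alpha_j\cdot\lambda^j\Big),
\end{equation}
where $W$ has bounded derivatives on $[-2c,2c]^d$ and $\alpha=\alpha(v)$ satisfies
\[
 \alpha_{j,i}(v)=\pm R_i|(gw)_i|^jf_j\big((gv)_i\big)\qquad\text{for }j\ge2.
\]

Let $\mathcal U(\alpha)$ be the supremum of the modulus of \eqref{weyl} over all $W$ of norm at most $1$ in $C^{d+1}([-2c,2c]^d)$. After a smooth truncation, $W$ has a Fourier series with coefficients $O\big((1+|m|)^{-d-1}\big)$, and each of its terms merely translates $\alpha_1$. So Theorem~\ref{vmv} gives $\|\mathcal U\|_{30}\ll L^{1/2+\epsilon}$ on $(\R^d/\mathfrak d^{-1})^5$.

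The inner sum attached to $v$ is $O(\mathcal U(\alpha))$ for every $\alpha$ in the box
\[
 \Omega_v=\big\{\alpha\;:\;|\alpha_{j,i}-\alpha_{j,i}(v)|\le L_i^{-j}\big\},
\]
whose volume is $\asymp L^{-15}$, because the difference of the phases can be absorbed into $W$. Let $\nu(\alpha)$ be the number of pairs $(v,\beta)\in\mathcal V\times(\mathfrak d^{-1})^5$ with $\alpha+\beta\in\Omega_v$. Integrating over the torus and using H\"older's inequality,
\begin{equation}\label{holder}
 S(F;g,x)\ll L^{14}\int\mathcal U\nu\ll L^{29/2+\epsilon}\Big(\int\nu\Big)^{14/15}\Big(\int\nu^2\Big)^{1/30}.
\end{equation}

Clearly $\int\nu\ll H^2L^{-15}$. Given $\alpha$ and $v$, Lemma~\ref{box}(a) leaves $O(1)$ choices for $\beta_1,\beta_2,\beta_3$. On every $\Omega_v$ we have $\alpha_{j,i}\ll T_iH_i^{-j}$ for $j=4,5$. So, given $\alpha$ alone, the number of choices for $(\beta_4,\beta_5)$ is $O(\mathcal D)$, where
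\[
 \mathcal D=(1+TH^{-4})(1+TH^{-5})\ll RH^{-3}+R^2H^{-7}.
\]
Cauchy's inequality in $(\beta_4,\beta_5)$ now gives $\int\nu^2\ll\mathcal DL^{-15}\mathcal K$. Here $\mathcal K$ counts the pairs $v,v'\in\mathcal V$ with $|\alpha_{j,i}(v)-\alpha_{j,i}(v')|\le2L_i^{-j}$ for $j=4,5$ and all $i$.

For such a pair put $z_i=(gv)_i/H_i$, $z_i'=(gv')_i/H_i$ and $u=g(v'-v)$. The conditions imply
\[
 f_4(z_i)-f_4(z_i')\ll T_i^{-1/3},\qquad f_5(z_i)-f_5(z_i')\ll T_i^{-1/6}.
\]
By (i) we get $|u_i|\ll L_i$, and then Taylor's formula gives $u_i\cdot\nabla f_4(z_i)\ll H_iT_i^{-1/3}$. If $u\ne0$ is given, (ii) confines $gv$ to $O(1)$ sectors of widths $O(H_iT_i^{-1/3}/|u_i|)$. We sum Lemma~\ref{sector} over the contents, which have norm $O(H)$, and then we sum over $u$ with Lemma~\ref{box}(c):
\begin{align*}
 \mathcal K&\ll H^2+\sum_{u\ne0}\Big(H+\frac{H^3T^{-1/3}}{\prod|u_i|}\Big)\\
 &\ll H^2+H^3T^{-1/3}+H^4T^{-1/2}\log^d(2+L)\ll H^{2}T^\epsilon .
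\end{align*}
In the last step we used $T\ge H^4$. On substituting in \eqref{holder} the powers of $L$ cancel, and we obtain $S(F;g,x)\ll T^{O(\epsilon)}H^{29/15}\mathcal D^{1/30}$, which is the claim.
\end{proof}

\begin{corollary}\label{all}
For any radial wave $F$ with $R\gg1$,
\[
 R^{1/2}H^{-3/2}\,|S(F;g,x)|\ll R^{28/45+\epsilon}\big(1+HR^{-17/45}\big).
\]
\end{corollary}

\begin{proof}
By Lemma~\ref{box}(c) the left-hand side is $O(R^{1/2}H^{1/2})$. This suffices if $R\ll1$, if $H\le R^{1/5}$ or if $H\ge R$. For $R^{1/5}\le H\le R^{4/15}$, Proposition~\ref{short} bounds it by $R^\epsilon$ times
\[
 R^{8/15}H^{1/3}+R^{17/30}H^{1/5}\le R^{28/45}+R^{31/50}\le 2R^{28/45}.
\]
For $R^{4/15}\le H\le R$, Proposition~\ref{long} bounds it by $R^\epsilon$ times
\[
 R^{2/3}H^{-1/6}+R^{19/36}H^{1/4}\le R^{28/45}+R^{28/45}\big(HR^{-17/45}\big)^{1/4}.\qedhere
\]
\end{proof}

\section{Proof of the main results}

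We begin by normalizing the lattice in Theorem~\ref{th2}. Its dual $\Lambda^*$ is also an $\OO$-lattice, so it spans a two-dimensional vector space over $K$. Hence it has finite index in $g\OO^2$ for some $g\in\mathrm{GL}_2(\R)^d$, and $\Lambda$ is a finite union of cosets of $(g\OO^2)^*$. The centres of the discs are arbitrary, and we are free to apply a fixed similarity in each plane. Thus we may assume
\[
 \Lambda^*=g\OO^2\qquad\text{with }g\in G .
\]

Fix a smooth radial function $\phi\ge0$ on $\R^2$, supported in the unit disc and with integral $1$. Let $\chi_{a,b}$ be the convolution of $b^{-2}\phi(\cdot/b)$ with the characteristic function of the disc of radius $a$ centred at the origin. In the following result only the product of the smoothing lengths is bounded from below.

\begin{proposition}\label{smooth}
Suppose that $R\gg1$, $0<\rho_i\le R_i$ and $\rho\gg R^{-17/45}$. Then, uniformly in $c\in\E$,
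\[
 \sum_{u\in\Lambda}\prod_{i=1}^d\chi_{R_i,\rho_i}(u_i-c_i)=\frac{\pi^dR^2}{|\Lambda|}+O\big(R^{28/45+\epsilon}\big).
\]
\end{proposition}

\begin{proof}
We apply Poisson summation, with
\[
 \widehat\chi_{R_i,\rho_i}(\xi_i)=\frac{R_i}{|\xi_i|}J_1(2\pi R_i|\xi_i|)\,\widehat\phi(\rho_i\xi_i).
\]
The frequency $\xi=0$ gives the main term. Any other $\xi\in g\OO^2$ has all its components different from zero, so we can insert a smooth radial partition of unity into ranges $H_i/2\le|\xi_i|\le2H_i$, with $H_i$ running over all the integral powers of $2$.

Recall that $J_1(2\pi|z|)/|z|$ is smooth on $\R^2$, and that for $t\ge1/2$
\[
 J_1(2\pi t)=t^{-1/2}\sum_\pm A_\pm(t)e(\pm t)\qquad\text{with}\quad A_\pm^{(k)}(t)\ll_k t^{-k}.
\]
Put $R_i'=\max(R_i,1/H_i)$. If $R_iH_i<1$, the factor $e(R_i'|\xi_i|)$ does not oscillate on the range considered and it may be inserted freely. Hence each dyadic block is a sum of $O(1)$ terms
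\[
 \prod_{i=1}^d\frac{(R_i/R_i')^2}{(1+\rho_iH_i)^{2}}\cdot (R')^{1/2}H^{-3/2}S(F;g,x),
\]
where $F$ is a radial wave with parameters $H_i,R_i'$, and $x$ depends on $c$.

We have $H(R')^{-17/45}\ll H\rho\le\prod(1+\rho_iH_i)$. So, by Corollary~\ref{all}, the block is
\[
 \ll R^{28/45+\epsilon}\prod_{i=1}^d\frac{\min(1,R_iH_i)}{1+\rho_iH_i}.
\]
The sum of the $i$-th factor over $H_i$ is $O\big(\log(2R_i/\rho_i)\big)$, and $R_i/\rho_i\le R/\rho\ll R^2$. This proves the result.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th2}]
The case $R<1$ follows from the case $R=1$ by enlarging a disc, so let $R\ge1$. Let $c_i$ be the centre of $D_i$ and let $\chi_i$ be the characteristic function of $D_i-c_i$. Define $J\ge0$ by $2^J\le R^{62/45}<2^{J+1}$ and put $\rho_i(j)=2^{-j-3}R_i$. Then
\begin{equation}\label{cross}
 \prod_{i=1}^d\rho_i(j_i)\gg R^{-17/45}\qquad\text{whenever}\quad j_1+\dots+j_d\le J .
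\end{equation}
Write $\chi_i=\sum_{j=0}^{J+1}\vartheta_{i,j}$, where
\[
 \vartheta_{i,j}=\begin{cases}
 \chi_{R_i,\rho_i(0)}&\text{if }j=0,\\
 \chi_{R_i,\rho_i(j)}-\chi_{R_i,\rho_i(j-1)}&\text{if }1\le j\le J,\\
 \chi_i-\chi_{R_i,\rho_i(J)}&\text{if }j=J+1.
 \end{cases}
\]
We have $|\vartheta_{i,j}|\le1$, and for $j\ge1$ this function is supported in the annulus $\big||z|-R_i\big|\le2\rho_i(j)$. The number of lattice points is the sum of the $(J+2)^d\ll R^\epsilon$ quantities
\[
 \Sigma(\mathbf j)=\sum_{u\in\Lambda}\prod_{i=1}^d\vartheta_{i,j_i}(u_i-c_i).
\]

Suppose first that $j_1+\dots+j_d\le J$. By \eqref{cross}, $\Sigma(\mathbf j)$ is a signed combination of at most $2^d$ sums to which Proposition~\ref{smooth} applies. Their main terms are all equal, so they cancel unless $\mathbf j=\mathbf 0$. These terms together give $\pi^dR^2/|\Lambda|+O(R^{28/45+2\epsilon})$.

Suppose now that $j_1+\dots+j_d>J$, and choose integers $0\le k_i\le j_i$ with sum $J$. With $\rho_i=\rho_i(k_i)$ we have
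\[
 |\vartheta_{i,j_i}|\le\begin{cases}
 \chi_{R_i+3\rho_i,\rho_i}-\chi_{R_i-3\rho_i,\rho_i}&\text{if }k_i\ge1,\\
 \chi_{2R_i,\rho_i}&\text{if }k_i=0.
 \end{cases}
\]
In both cases the radii are comparable with $R_i$ and the majorant has integral $O(2^{-k_i}R_i^2)$. Multiply out the majorants and apply Proposition~\ref{smooth} to each term, as \eqref{cross} permits. The main terms recombine into the product of the integrals divided by $|\Lambda|$. Hence
\[
 \Sigma(\mathbf j)\ll2^{-J}R^2+R^{28/45+\epsilon}\ll R^{28/45+\epsilon},
\]
and summing over $\mathbf j$ finishes the proof.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th1} and Corollary~\ref{cm}]
The sum in \eqref{schaal} counts the points of $\OO^2$, a lattice of covolume $\Delta$, in the product of the open discs of radii $R_i=V_i^{1/2}$ centred at the origin. Here $R^{28/45}=V^{14/45}$.

For the corollary let $K$ be the maximal real subfield, so that $n=2d$. Choosing one complex embedding above each real embedding of $K$ turns the ring of integers into an $\OO$-lattice in $\C^d=\E$ of covolume $2^{-d}|\Delta'|^{1/2}$. We apply Theorem~\ref{th2} with all the radii equal to $B$.
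\end{proof}

\section{Appendix. Numerical considerations}

The table collects the bounds used in Corollary~\ref{all}. A block of frequencies with $H=R^h$ contributes $O(R^{E(h)+\epsilon})$ to the error term. The last column corresponds to the annuli that were estimated by their volume.

\medskip

\begin{center}
\renewcommand{\arraystretch}{1.5}
\small
\begin{tabular}{r|c|c|c|c|c|c|}
\hline
$h$ & $[0,\frac29]$ & $[\frac29,\frac14]$ & $[\frac14,\frac4{15}]$ & $[\frac4{15},\frac13]$ & $[\frac13,\frac{17}{45}]$ & $\ge\frac{17}{45}$\\
\hline
$E(h)$ & $\frac12+\frac h2$ & $\frac{17}{30}+\frac h5$ & $\frac8{15}+\frac h3$ & $\frac23-\frac h6$ & $\frac{19}{36}+\frac h4$ & $\frac{28}{45}$\\
\hline
\end{tabular}
\end{center}

\medskip

The maximum $28/45$ is attained both at $h=4/15$ and at $h=17/45$. To lower the exponent along these lines one must therefore gain at the two points at once. The expected value for Theorem~\ref{th1} is $1/4$, as over $\Q$, and it remains out of reach.

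\end{document}
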